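\documentclass[12pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\bE}{\mathbb E}
\newcommand{\sB}{\mathsf B}
\newcommand{\E}{{\rm e}}
\newcommand{\I}{{\rm i}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\Heff}{H_{\rm eff}}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Exact elimination of gapped modes]{Exact elimination of gapped modes and the Mott gap for interacting fermions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider lattice fermion systems in which some modes have an excitation gap, while the remaining degrees of freedom are arbitrary and may be gapless. We prove that, at weak coupling between the two, the gapped modes can be eliminated exactly. Below the gap, the system has the same eigenvalues as a quasi-local Hamiltonian for the remaining degrees of freedom, and the eigenvectors are related by a quasi-local unitary. All bounds are uniform in the volume, whereas the usual Schrieffer--Wolff transformation leaves an error proportional to it. For the half-filled Hubbard model at strong repulsion, in any dimension, this gives an exact reduction to a spin model and Kohn's criterion for an insulator. We also prove an explicit lower bound on the Mott gap.
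\end{abstract}

\maketitle

\section{Introduction}

This paper is about fermion systems in which only some of the excitations have a gap. The Hamiltonian is $H=H_0+V$, where $H_0$ assigns a positive energy to a certain set of modes and $V$ is locally small. About the other degrees of freedom we assume nothing but locality. It is standard practice to remove the gapped modes and to work with an effective Hamiltonian for the rest. We show that this can be done without any error, uniformly in the volume.

The general statement is given in Section \ref{sec:setup}. We first describe the outcome for the Hubbard model on $\Lambda=(\mathbb Z/L\mathbb Z)^d$,
\begin{equation}\label{hubbard}
H=\frac U2\sum_x(n_x-1)^2+\sum_{x\ne y}\sum_{\sigma=\uparrow,\downarrow}t(x,y)\,c^+_{x\sigma}c^-_{y\sigma},
\qquad n_x=n_{x\uparrow}+n_{x\downarrow}.
\end{equation}
Here $t(x,y)=\overline{t(y,x)}$ vanishes when the graph distance $|x-y|$ exceeds $r_0$. Put $w=\max_x\sum_y|t(x,y)|$. For nearest-neighbour hopping, $2w$ is the bandwidth. Let $E(q)$ be the lowest energy at charge $Q=\sum_x(n_x-1)=q$, and let $E_0\le E_1\le\dots$ be the eigenvalues at half filling, $Q=0$.

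\begin{theorem}\label{thm:hubbard}
{\rm (1)} If $U>2(1+\sqrt2)\,w$, then for all $L$ and $q$
\[
E(q)\ \ge\ E(0)+\tfrac12|q|\sqrt{(U-2w)^2-8w^2}\,.
\]
Moreover, there are $\eps_0,\gamma,C>0$, depending only on $d$ and $r_0$, such that the following holds for $w\le\eps_0U$.

{\rm (2)} There is an $SU(2)$-equivariant isometry $J$ from $(\mathbb C^2)^{\otimes\Lambda}$ into the sector $Q=0$ whose range contains every eigenvector in that sector with energy at most $E_0+0.9\,U$. It is the restriction of a quasi-local unitary to the singly occupied states, and
\[
J^*HJ=\sum_{\{x,y\}}\frac{4|t(x,y)|^2}{U}\Big(\mathbf S_x\cdot\mathbf S_y-\frac14\Big)+\sum_x\sum_{r\ge0}\Psi_{x,r},
\qquad \norm{\Psi_{x,r}}\le C\,\frac{w^3}{U^2}\,\E^{-r^\gamma},
\]
where $\Psi_{x,r}$ acts on the spins within distance $r$ of $x$. In particular, up to $E_0+0.9\,U$ this spin Hamiltonian has exactly the eigenvalues $E_j$.

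{\rm (3)} In every normalized state in $\Ran J$, $|\langle c^+_{x\sigma}c^-_{y\sigma'}\rangle|\le C\E^{-|x-y|^\gamma}$. If a flux $\phi$ is threaded through the torus, then $|E_j(\phi)-E_j|\le CU\E^{-L^\gamma}$ whenever $E_j\le E_0+0.8\,U$.
\end{theorem}

Note that the hopping need not be real, bipartite or translation invariant. Nothing is assumed about the magnetic ground state, which may be ordered, a spin liquid or glassy. The energy window in (2) is of order $U$, far above the exchange energy $w^2/U$. Part (1) says that the system is incompressible, with a charge gap $E(1)+E(-1)-2E(0)\ge U-2w-\mathcal O(w^2/U)$. The first two terms agree with the Bethe ansatz solution in one dimension \cite{LW}. The flux insensitivity in (3) is Kohn's definition of an insulator \cite{Kohn}. We know of no earlier proof of (1) or (3) for $d\ge2$, nor of (2) in any dimension.

The stability of a gap above a \emph{single} ground state, or above finitely many, is well understood. For weakly interacting fermions it was proven by Hastings \cite{H19} and by De Roeck and Salmhofer \cite{DS}, see also \cite{Koma}. For spin systems we refer to \cite{Yar,BHM,MZ,FP}. Our starting point was the question of what remains of the theorem of \cite{DS} when there are exponentially many states below the gap, so that $H$ need not have any spectral gap at all. Results on such situations use special structure, like a Peierls condition \cite{YL26} or reflection positivity \cite{GP}. The convergent expansion for the Hubbard model in \cite{Ue} requires a temperature above the exchange energy.

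The general tool for this situation is the Schrieffer--Wolff transformation \cite{SW,MGY}. Its rigorous versions are of two kinds.
\begin{enumerate}
\item One stops at a fixed order, and the remainder is a power of the coupling per site \cite{DFF,BDL}.
\item One stops at the optimal order, and the remainder per site is exponentially small in an inverse power of the coupling \cite{ADHH,YL23}.
\end{enumerate}
In both cases the remainder is extensive. It exceeds the gap in large volumes, and it can be controlled only if the effective model is itself known to be stable. The series is not expected to converge, because at positive energy density the low-energy degrees of freedom can combine to create gapped excitations.

We therefore do not try to block-diagonalize $H$. We ask only for a quasi-local unitary that moves the \emph{low-energy states} into the subspace in which the gapped modes are empty. The Hamiltonian is used once, to construct operators that are close to the annihilation operators of these modes and annihilate all low-energy states exactly. Such energy-decreasing operators are familiar from quantum field theory \cite{Bu} and from dissipative state preparation \cite{DCL}. The main step, Theorem \ref{thm:rigid}, is a rigidity statement for them. It is proven by a Newton iteration in which the Hamiltonian is replaced, at every step, by a new frustration-free one. Quadratically convergent iterations were used for gapped ground states in \cite{BHM}.

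Our result has limits. The tails of the effective Hamiltonian are bounded by a stretched exponential only. The gapped excitations must be removable one by one, which excludes anyons. For the Hubbard model we say nothing about small $U$, and we do not prove magnetic order \cite{Lieb}. At large $U$, Theorem \ref{thm:hubbard} turns that problem into one about spins.

Section \ref{sec:setup} contains the general theorem and its applications. Theorem \ref{thm:rigid} is proven in Section \ref{sec:proof}. The explicit bound of Theorem \ref{thm:hubbard}(1) has an independent proof, given in Section \ref{sec:loops}. The locality estimates are collected in the Appendix.

\section{Setup and main result}\label{sec:setup}

\subsection{The algebra}

Let $\Lambda$ be a finite connected graph whose balls $\Lambda_{x,r}=\{y:|x-y|\le r\}$ have at most $C_0(1+r)^d$ sites. Each site carries finitely many fermion modes and possibly a finite spin. The operators on $X\subset\Lambda$ form the algebra $\cA_X$, which is graded by fermion parity. Let $\bE_{x,r}$ be the trace-preserving conditional expectation onto $\cA_{\Lambda_{x,r}}$. It is a contraction. The \emph{shells} of an operator $A$ around $x$ are $A^{[r]}=(\bE_{x,r}-\bE_{x,r-1})A$, with $\bE_{x,-1}=0$. They sum to $A$.

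\subsection{Norms}

For $0<\gamma\le1$ and $\ell\ge1$ let
\begin{equation}\label{norm}
\norm A_{x,\gamma,\ell}=\norm A+\max_{r\in\mathbb N_0}\E^{(r/\ell)^\gamma}\norm{A-\bE_{x,r}A}.
\end{equation}
A \emph{family} $A=(A_\alpha)$ consists of operators of definite parity. Each label $\alpha$ has a position $x_\alpha$, and there are at most $C_0$ labels per site. We write
\[
\norm A_{\gamma,\ell}=\max_\alpha\norm{A_\alpha}_{x_\alpha,\gamma,\ell},\qquad
\norm A_\gamma=\norm A_{\gamma,1},\qquad
|A|^2=\sum_\alpha A_\alpha^*A_\alpha .
\]
For $\gamma'<\gamma$ one has $\norm A_{\gamma'}\le C(\gamma,\gamma',\ell)\norm A_{\gamma,\ell}$. An \emph{interaction} is a family $(\Phi_x)_{x\in\Lambda}$ of even operators, and we denote its sum by the same letter. A unitary is \emph{$(\gamma,\eta)$-local} if it is the time-one propagator of a self-adjoint interaction $G(s)$ with $\sup_s\norm{G(s)}_\gamma\le\eta$.

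Unless stated otherwise, constants depend only on $d$, $\gamma$ and $C_0$. They never depend on $\Lambda$.

\subsection{The gapped modes}

The modes to be eliminated are described by a family $a=(a_\alpha)$ with $\norm a_\gamma\le C_0$, of one of two types.
\begin{itemize}
\item[(S)] \emph{Site modes.} Each $a_\alpha$ lies in $\cA_{\{x_\alpha\}}$, and $q_x=\sum_{x_\alpha=x}a_\alpha^*a_\alpha$ satisfies $[q_{x_\alpha},a_\alpha]=-a_\alpha$.
\item[(B)] \emph{Band modes.} The $a_\alpha$ are linear in the fermion operators, $\{a_\alpha,a_\beta\}=0$, and the matrix $\Gamma_{\alpha\beta}=\{a_\alpha,a^*_\beta\}$ is a projection.
\end{itemize}
In case (B) we have $a_\alpha=\sum_\beta\Gamma_{\alpha\beta}a_\beta$. No localized orthonormal basis is required, so the bands may have nonzero Chern numbers. In both cases the number operator
\[
N=|a|^2\qquad\text{satisfies}\qquad[N,a_\alpha]=-a_\alpha .
\]
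Since $N\ge0$, its spectrum lies in $\mathbb N_0$. Let $P$ be the projection onto $\ker N$. Its range is the Hilbert space of the remaining degrees of freedom. We say that $A$ has \emph{degree} $k$ if $[N,A]=kA$. With $\vartheta_\theta(A)=\E^{\I\theta N}A\E^{-\I\theta N}$, the component of degree $k$ of any $A$ is $\frac1{2\pi}\int_0^{2\pi}\E^{-\I k\theta}\vartheta_\theta(A)\dd\theta$.

A \emph{symmetry} is a parity-preserving unitary conjugation that maps each $\cA_{\{x\}}$ onto $\cA_{\{gx\}}$, for a graph automorphism $g$, and maps the $a_\alpha$ at $x$ to the $a_\alpha$ at $gx$ up to a unitary matrix.

\subsection{The Hamiltonian}

Let
\[
H=H_0+V,\qquad H_0=\sum_xh_x+\Phi ,
\]
where $\Phi$ and $V$ are self-adjoint interactions, and the $h_x\in\cA_{\{x\}}$ are even, self-adjoint and of arbitrary size. An operator has \emph{energy transfer in $I$} if its matrix element from an eigenvector of energy $E$ to one of energy $E'$ vanishes unless $E'-E\in I$. Our only spectral assumption is that, for some $0<\Delta\le\Delta_1$,
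\begin{equation}\label{gap}
\text{with respect to $H_0$, every $a_\alpha$ has energy transfer in }[-\Delta_1,-\Delta].
\end{equation}
This places no restriction on the spectrum of $H_0$ in $\Ran P$. We denote the lowest eigenvalue of $H$ by $E_0$.

\subsection{Persistence of the gap}

\begin{theorem}\label{thm:main}
There are $\eps_0,\gamma',C>0$ with the following property. Assume \eqref{gap}, and let
\[
0<\delta<\Delta,\qquad\norm\Phi_\gamma\le C_0\delta,\qquad\norm V_\gamma\le\eps\delta,\qquad\eps\le\eps_0 .
\]
Then there is a $(\gamma',C\eps)$-local unitary $\cU$ such that
\begin{enumerate}
\item[(a)] every eigenvector of $H$ with energy at most $E_0+\Delta-\delta$ lies in $\cU\Ran P$;
\item[(b)] $\cU N\cU^*\le C\Delta_1(\Delta-\delta)^{-2}\,(H-E_0)$;
\item[(c)] every symmetry that leaves $H$ invariant maps the generator $G_x(s)$ of $\cU$ to $G_{gx}(s)$.
\end{enumerate}
Suppose in addition that $V=D+W$, where $H_0$ and $D$ commute with $N$, and that $\norm D_\gamma\le\eps\delta$ and $\norm W_\gamma\le\eps^n\delta$. Then $\cU$ can be chosen $(\gamma',C\eps^n)$-local. In this case the constants also depend on $n$, and {\rm(c)} holds for the symmetries of $H$ that leave $H_0+D$ invariant.
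\end{theorem}

Since $C_0$ is arbitrary, $\delta$ can be taken as small as we like for given $H_0$, at the price of a smaller $V$. Part (b) extends (a) to all energies: in any state, the density of dressed excitations is bounded by the excess energy density.

\begin{corollary}\label{cor}
Let $\Heff=P\cU^*H\cU P$, acting on $\Ran P$. Up to the energy $E_0+\Delta-\delta$, the eigenvalues of $\Heff$ and $H$ coincide, with multiplicities, and $\cU$ maps eigenvectors to eigenvectors. The operator $\Heff$ is the compression of an interaction whose $\gamma''$-norm is at most $C(\max_x\norm{h_x}+\delta)$, for some $\gamma''>0$.
\end{corollary}

\begin{proof}
By (a), the spectral subspace of $\cU^*H\cU$ up to this energy lies in $\Ran P$. Its orthogonal complement in $\Ran P$ is invariant under $\Heff$ and has higher energy. The last statement follows from Lemma \ref{lem:local}(iii).
\end{proof}

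Theorem \ref{thm:main} follows from the next result, in which no Hamiltonian appears. Here and below, $R_\alpha$ has the same parity as $a_\alpha$.

\begin{theorem}\label{thm:rigid}
There are $\eps_0,\gamma',C>0$ such that for every family $R$ with $\norm R_\gamma\le\eps\le\eps_0$ there is a $(\gamma',C\eps)$-local unitary $\cU$ with
\begin{equation}\label{rigid}
\cU N\cU^*\le(1+C\eps)\,|a-R|^2 .
\end{equation}
It has the form $\cU=\E^S\cU'$, where $S$ is an interaction with $\norm S_{\gamma'}\le C\eps$ and no component of degree zero, and $\cU'$ is $(\gamma',C\eps^2)$-local. If $R$ transforms like $a$ under a symmetry, then this symmetry maps the generator $G_x(s)$ of $\cU$ to $G_{gx}(s)$.
\end{theorem}

Note that the operators $a_\alpha-R_\alpha$ are not required to satisfy any commutation relations. Their common kernel may be much smaller than $\Ran P$, and \eqref{rigid} shows that it is contained in $\cU\Ran P$.

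Two lemmas connect this to $H$. The first uses the usual filtering of the Heisenberg evolution, as in \cite{HK}.

\begin{lemma}\label{lem:filter}
Under the hypotheses of Theorem \ref{thm:main} there is a family $R$ with $\norm R_{\gamma/3}\le C\eps$ such that, with respect to $H$, every $\tilde a_\alpha=a_\alpha-R_\alpha$ has energy transfer in the open interval $(-\Delta_1-\delta,-\Delta+\delta)$.
\end{lemma}

\begin{proof}
Choose units with $\delta=1$. Let $\chi$ be supported in this interval and equal to $1$ on $[-\Delta_1,-\Delta]$. We take $\chi'$ to be the difference of two translates of a fixed bump function whose Fourier transform is $\mathcal O(\E^{-\sqrt{|t|}})$. Then
\[
\chi(\omega)=\int k(t)\E^{\I t\omega}\dd t,\qquad|k(t)|\le C|t|^{-1}\E^{-\sqrt{|t|}} .
\]
Let $\tau_t$ and $\tau^0_t$ be the Heisenberg evolutions of $H$ and $H_0$. The operator $\tilde a_\alpha=\int k(t)\tau_t(a_\alpha)\dd t$ has the required energy transfer. By \eqref{gap}, $a_\alpha=\int k(t)\tau_t^0(a_\alpha)\dd t$. Hence
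\[
R_\alpha=\int k(t)Y_\alpha(t)\dd t,\qquad
Y_\alpha(t)=-\I\int_0^t\tau_s\big([V,\tau^0_{t-s}(a_\alpha)]\big)\dd s .
\]
Lemma \ref{lem:local} gives $\norm{Y(t)}_{\gamma,C}\le C\eps|t|\E^{C|t|}$. It also shows that $\tau^0_s(a_\alpha)$ has tails bounded by $C\min\{1,\E^{C|s|-(r/C)^\gamma}\}$, so that $\norm{\tau_s^0(a)}_{\gamma,\ell}\le C$ for $\ell=C(1+|s|)^{1/\gamma}$. By Lemma \ref{lem:local}(ii), therefore, $\norm{Y_\alpha(t)}\le C\eps|t|(1+|t|)^{C}$. This bounds $\norm{R_\alpha}$ by $C\eps$. To bound the tail of $R_\alpha$ beyond distance $r$, use the first estimate for $|t|\le cr^\gamma$ and the second for larger $|t|$. For small $c$ the result is at most $C\eps\,\E^{-c'r^{\gamma/2}}$.
\end{proof}

The second lemma is a variant of an argument of Buchholz \cite{Bu}.

\begin{lemma}\label{lem:buchholz}
Put $\Delta'=\Delta-\delta$ and $K=H-E_0$. Then $|\tilde a|^2$ vanishes on the spectral subspace $K\le\Delta'$, and $|\tilde a|^2\le C\Delta_1\Delta'^{-2}K$.
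\end{lemma}

\begin{proof}
The first statement holds because $\tilde a_\alpha$ lowers the energy by more than $\Delta'$. Let $M=|\tilde a|^2$, and let $f(E)$ be the norm of its compression to the subspace $K\le E$. The graded commutators $[\tilde a_\alpha,\tilde a^*_\beta\}$ have norms whose sums over $\alpha$ or over $\beta$ are bounded by a constant $\kappa$. Take a unit vector $\psi$ with $K\le E$, and commute the two middle factors of $M^2=\sum\tilde a_\alpha^*\tilde a_\alpha\tilde a^*_\beta\tilde a_\beta$. The Schwarz inequality gives
\[
\langle\psi,M\psi\rangle^2\le\norm{M\psi}^2\le\kappa\langle\psi,M\psi\rangle+\sum_{\alpha,\beta}\norm{\tilde a_\alpha\tilde a_\beta\psi}^2
\le\big(\kappa+f(E-\Delta')\big)\langle\psi,M\psi\rangle .
\]
By induction, $f(E)\le\kappa E/\Delta'$. Let $\Pi_j$ be the spectral projection of $K$ for $[2j\Delta_1,2(j+1)\Delta_1)$. Since $M\ge0$ has energy transfer in $(-2\Delta_1,2\Delta_1)$, we have $M\le3\sum_j\Pi_jM\Pi_j$. The $j$-th term has norm at most $2\kappa(j+1)\Delta_1/\Delta'$, and it is supported where $K\ge\max\{2j\Delta_1,\Delta'\}$. It is therefore at most $2\kappa\Delta_1\Delta'^{-2}K\Pi_j$.
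\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:rigid}, with exponent $\gamma/3$, to the family $R$ of Lemma \ref{lem:filter}. This gives
\begin{equation}\label{key}
\cU N\cU^*\le C|\tilde a|^2 ,
\end{equation}
and (a) and (b) follow from Lemma \ref{lem:buchholz}. Part (c) holds because $\tilde a$ is defined in terms of $a$ and $H$ alone.

For the last statement, let $R^0$ be the family of Lemma \ref{lem:filter} for $H_0+D$. It has degree $-1$ and size $\mathcal O(\eps)$. The proof of that lemma, applied to the pair $H_0+D$ and $H$, gives $\norm{R-R^0}_{\gamma/3}\le C\eps^n$. By Lemma \ref{lem:division} below, $R^0=\sB a$ with an operator-valued matrix $\sB$ of size $\mathcal O(\eps)$. Thus $\tilde a=(1-\sB)a-(R-R^0)$, and
\[
\sum_{j<n}\sB^j\tilde a=a-\hat R,\qquad\hat R=\sB^na+\sum_{j<n}\sB^j(R-R^0).
\]
By \eqref{schur}, $\norm{\hat R}_{\gamma/4}\le C\eps^n$ and $|a-\hat R|^2\le C|\tilde a|^2$. Applying Theorem \ref{thm:rigid} to $\hat R$ gives \eqref{key} again.
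\end{proof}

\subsection{Example: projection to partially filled bands}

Let $H_0$ be the second quantization of a bounded one-particle Hamiltonian with exponentially decaying kernel. We may add to it any short-range Hamiltonian for a system of spins. Assume that the one-particle spectrum consists of three parts
\[
\sigma_-\subset(-\infty,-\Delta],\qquad\sigma_0,\qquad\sigma_+\subset[\Delta,\infty),
\]
separated by gaps that are uniform in $\Lambda$. The spectral projections $p_\pm$ for $\sigma_\pm$ have exponentially decaying kernels, by the Combes--Thomas estimate. The operators $(p_+c^-)_x$ and $(p_-c^-)_x^*$ are band modes and satisfy \eqref{gap}. In the states of $\Ran P$, the bands $\sigma_-$ are full and the bands $\sigma_+$ are empty.

Hence, for every sufficiently weak short-range interaction $V$, the remote bands can be eliminated exactly. The bands in $\sigma_0$ may form a metal, or they may be flat Chern bands in which the interaction dominates. Since $H_0$ commutes with $N$ and $S$ has no component of degree zero, $P[H_0,S]P=0$. The factorization $\cU=\E^S\cU'$ then shows that
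\[
\Heff=PHP+P\Psi P,\qquad\norm\Psi_{\gamma''}\le C\norm V_\gamma^2 ,
\]
where $C$ now depends on $H_0$ and $\delta$. The first term is the usual projected Hamiltonian, and the second contains all effects of band mixing.

If $\sigma_0$ is empty and there are no spins, then $P$ has rank one. We recover the unique ground state and the gap of \cite{H19,DS}, for self-adjoint short-range interactions.

\subsection{Example: the Hubbard model}

We now prove parts (2) and (3) of Theorem \ref{thm:hubbard}. The operators
\[
2^{-1/2}\,c^-_{x\sigma}n_{x,-\sigma},\qquad2^{-1/2}\,c^+_{x\sigma}(1-n_{x,-\sigma})
\]
are site modes with $N=\sum_x(n_x-1)^2$. They satisfy \eqref{gap} for $H_0=\frac U2N$, with $\Delta=\Delta_1=U/2$. We take $\delta=U/20$. The range of $P$ is the spin space $(\mathbb C^2)^{\otimes\Lambda}$.

The usual transformation to second order \cite{MGY,DFF} provides a finite-range, anti-self-adjoint interaction $A$ of size $\mathcal O(w/U)$ with
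\[
\E^{-A}H\E^A=\tfrac U2N+D+W .
\]
Here $D$ has finite range and size $\mathcal O(w)$, it commutes with $N$, and $PDP$ is the Heisenberg term in Theorem \ref{thm:hubbard}. The remainder is a Taylor remainder of third order, so $\norm W_{1/2}\le Cw^3/U^2$ by Lemma \ref{lem:local}. All terms are invariant under spin rotations and conserve charge. Apply Theorem \ref{thm:main} to $\E^{-A}H\E^A$ with $n=3$, and let $J$ be the restriction of $\E^A\cU$ to $\Ran P$. Then $J^*HJ$ has the stated form, by Lemma \ref{lem:local} and a decomposition into shells.

By (a), all states with energy at most $E_0+U/2-\delta$ have $Q=0$. Let $\psi$ be an eigenvector of $\E^{-A}H\E^A$ with $Q=0$ and energy at most $E_0+U-2\delta$. Then $\tilde a_\alpha\psi$ has charge $\pm1$ and energy below $E_0+U/2-\delta$, so it vanishes. By \eqref{key}, $\psi\in\cU\Ran P$. This proves (2).

For (3), conjugate $c^+_{x\sigma}$ and $c^-_{y\sigma'}$ with $\E^A\cU$ and truncate the results to disjoint balls around $x$ and $y$. The error is a stretched exponential in $|x-y|$. The product of the truncated operators changes the charge in each ball, so its compression by $P$ vanishes.

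The flux is inserted by multiplying the hopping terms that cross a fixed hyperplane by $\E^{\pm\I\phi}$. We may assume that $L$ is large. Truncate the generator of $\E^A\cU$ to balls of radius $L/20$. Each of its terms conserves charge. Conjugate those that meet the hyperplane by $\E^{\I\phi Q_Y}$, where $Y$ is the part of the ball on one side of it and $Q_Y=\sum_{x\in Y}(n_x-1)$. Applied to the terms of $H$, this rule produces $H(\phi)$. Applied to the generator, it defines an isometry $J_\phi$.

By Lemma \ref{lem:local}(iii), the conjugate of a term of $H(\phi)$ at $y$ is determined, up to $CU\E^{-cL^{\gamma'}}$, by the generator in $\Lambda_{y,L/5}$. In that ball all the modifications amount to one conjugation by an operator $\E^{\I\phi Q_Y}$, which acts trivially on $\Ran P$. Hence
\[
\norm{J_\phi^*H(\phi)J_\phi-J^*HJ}\le CU\E^{-L^\gamma}
\]
for a suitable $\gamma$. The min-max principle gives $E_j(\phi)\le E_j+CU\E^{-L^\gamma}$ for all $E_j$ in the window of (2). Exchanging $H$ and $H(\phi)$ gives the reverse bound, first for $j=0$ and then for $E_j\le E_0+0.8\,U$. This proves (3).

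Two variants need no further work. With only the modes $2^{-1/2}c^-_{x\sigma}n_{x,-\sigma}$, Theorem \ref{thm:main} applies to $H-\mu Q$ for all $\mu\le0$. It reduces the doped model exactly to a quasi-local $t$--$J$ model without double occupancy. For $U<0$ and $|\mu|\le|U|/4$, the modes $c^-_{x\sigma}(1-n_{x,-\sigma})$ give an exact reduction to hard-core pairs, and hence a uniform spin gap.

\section{Proof of Theorem \ref{thm:rigid}}\label{sec:proof}

The exponent $\gamma$ is fixed in this section, and we write $\norm\cdot_{x,\ell}$ and $\norm\cdot_\ell$ for $\norm\cdot_{x,\gamma,\ell}$ and $\norm\cdot_{\gamma,\ell}$. The constants $C$ and $p$ may grow from line to line but do not depend on $\ell$.

\subsection{Operators of negative degree}

An operator that removes an excitation can be divided on the right by the $a_\beta$, in a local way.

\begin{lemma}\label{lem:division}
Every operator $B$ of degree $-1$ can be written as $B=\sum_\beta B_\beta a_\beta$, where, for a given site $x$ and all $\ell\ge1$,
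\begin{equation}\label{division}
\norm{B_\beta}_{x,C\ell}\le C\ell^p\,\E^{-2(|x-x_\beta|/C\ell)^\gamma}\norm B_{x,\ell}.
\end{equation}
The construction is linear in $B$ and covariant under symmetries. Consequently, a family $B$ of degree $-1$ has the form $B=\sB a$, with an operator-valued matrix $\sB$ such that for every family $A$
\begin{equation}\label{schur}
\norm{\sB A}_{C\ell}\le C\ell^p\norm B_\ell\norm A_\ell,\qquad|\sB A|^2\le\big(C\ell^p\norm B_\ell\big)^2|A|^2 .
\end{equation}
\end{lemma}

\begin{proof}
For site modes, $\vartheta_\theta$ commutes with $\bE_{x,r}$, so each shell $B^{[r]}$ has degree $-1$. It therefore vanishes on the kernel of $N_r=\sum_{y\in\Lambda_{x,r}}q_y$. Let $N_r^{-1}$ be the inverse of $N_r$ on its range and zero on its kernel, so that $\norm{N_r^{-1}}\le1$. Then $B^{[r]}=B^{[r]}N_r^{-1}N_r$, and we may take
\[
B_\beta=\sum_{r\ge|x-x_\beta|}B^{[r]}N_r^{-1}a_\beta^* .
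\]
The $r$-th term is supported in $\Lambda_{x,r}$ and has norm at most $C\E^{-(r/\ell)^\gamma}\norm B_{x,\ell}$. Summing gives \eqref{division}.

For band modes we use a doubling similar to that of \cite{H19}. Add an auxiliary fermion mode with annihilation operator $f_\alpha$ at $x_\alpha$, for each $\alpha$. The interaction $Z=\frac\pi2\sum_\alpha(f^*_\alpha a_\alpha-a_\alpha^*f_\alpha)$ satisfies $[f,Z]=\frac\pi2a$ and $[a,Z]=-\frac\pi2\Gamma f$. Hence
\[
\E^{-Z}f\E^Z=a+(1-\Gamma)f,\qquad\E^{-Z}|f|^2\E^Z=N+|(1-\Gamma)f|^2 .
\]
The last term commutes with $B$, so $\E^ZB\E^{-Z}$ has degree $-1$ for the site modes $f$. Divide it as above and conjugate back, using Lemma \ref{lem:local}(iii) both times. This gives $B=\sum_\beta\hat B_\beta\,(a+(1-\Gamma)f)_\beta$, where $\hat B_\beta$ obeys \eqref{division}. Now compress to the vacuum of the auxiliary modes. The $f$ on the right drop out, and the compression does not increase norms or supports. For covariance, let $f$ transform like $a$.

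The first bound in \eqref{schur} follows from \eqref{division} and Lemma \ref{lem:local}(i). The second is Schur's test for the matrix of norms $\norm{\sB_{\alpha\beta}}$.
\end{proof}

\subsection{The Newton step}

\begin{lemma}\label{lem:newton}
There are constants $C_1\ge2$ and $p$ with the following property. Let $\ell\ge1$, $\norm R_\ell\le\eps$ and $\eta=C_1\ell^p\eps\le1$. Then there are an anti-self-adjoint interaction $S$ without component of degree zero and a family $R'$ such that
\[
\norm S_{C_1\ell}\le\eta,\qquad\norm{R'}_{C_1\ell}\le\eta\,\eps,\qquad|a-R'|^2\le(1+\eta)^2\,\E^{-S}|a-R|^2\E^S .
\]
Both depend covariantly on $R$.
\end{lemma}

\begin{proof}
We write $O_k$ for a family or an interaction whose $\norm\cdot_{C\ell}$-norm is at most $C\ell^p\eps^k$. We apply Lemmas \ref{lem:division} and \ref{lem:local} a bounded number of times, always for evolution times at most $2\pi$. Every generator that occurs is $O_1$ or $N+O_1$. If $C_1$ and $p$ are chosen large enough at the end, the condition $\eta\le1$ ensures that Lemma \ref{lem:local}(iii) applies to all of them with $v\le C$.

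\emph{Step 1: the rotation.} Let $X_x=\sum_{x_\alpha=x}(a_\alpha^*R_\alpha+R_\alpha^*a_\alpha)$, let $\bar X_x$ be its component of degree zero, and put
\[
S_x=\frac{\I}{2\pi}\int_0^{2\pi}(\theta-\pi)\,\vartheta_\theta(X_x)\dd\theta .
\]
This integral multiplies the component of degree $k\ne0$ by $1/k$ and removes that of degree zero. Thus $S^*=-S$ and $[N,S]=X-\bar X$, and $X$, $\bar X$ and $S$ are $O_1$. By Taylor's formula,
\[
b_\alpha:=\E^{-S}(a_\alpha-R_\alpha)\E^S=a_\alpha-R_\alpha+[a_\alpha,S]+O_2 .
\]
Since $\sum_\alpha\big(a^*_\alpha[a_\alpha,S]+[a_\alpha,S]^*a_\alpha\big)=[N,S]$, we obtain
\begin{equation}\label{Nprime}
N':=|b|^2=\E^{-S}|a-R|^2\E^S=N-X+[N,S]+O_2=N-\bar X+O_2 .
\end{equation}

\emph{Step 2: averaging.} Define
\[
\hat a_\alpha=\frac1{2\pi}\int_0^{2\pi}\E^{\I\theta}\,\E^{\I\theta N'}b_\alpha\E^{-\I\theta N'}\dd\theta .
\]
By the Schwarz inequality, and because $|b|^2$ is the generator $N'$ itself,
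\begin{equation}\label{cs}
|\hat a|^2\le\frac1{2\pi}\int_0^{2\pi}\E^{\I\theta N'}|b|^2\E^{-\I\theta N'}\dd\theta=N' .
\end{equation}
By \eqref{Nprime}, Duhamel's formula and $b=a+O_1$,
\[
\E^{\I\theta N'}b_\alpha\E^{-\I\theta N'}=\vartheta_\theta(b_\alpha)-\I\int_0^\theta\vartheta_s\big([\bar X,\vartheta_{\theta-s}(a_\alpha)]\big)\dd s+O_2 .
\]
The average of the first term against $\E^{\I\theta}$ is the component of $b_\alpha$ of degree $-1$. The second term has degree $-1$ already, because $\bar X$ has degree zero. So, if $B_\alpha$ denotes the component of $\hat a_\alpha-a_\alpha$ of degree $-1$, then
\begin{equation}\label{ahat}
B=O_1,\qquad\hat a-a-B=O_2 .
\end{equation}

\emph{Step 3: division.} Write $B=\sB a$ as in Lemma \ref{lem:division}, and define $R'$ by
\[
a-R'=\hat a-\sB b,\qquad\text{that is,}\qquad R'=-(\hat a-a-B)+\sB(b-a).
\]
By \eqref{ahat} and \eqref{schur}, $R'=O_2$. For any vector $\psi$, the triangle inequality together with \eqref{cs} and \eqref{schur} gives
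\[
\langle\psi,|a-R'|^2\psi\rangle^{1/2}\le\langle\psi,|\hat a|^2\psi\rangle^{1/2}+\langle\psi,|\sB b|^2\psi\rangle^{1/2}\le(1+C\ell^p\eps)\langle\psi,N'\psi\rangle^{1/2}.
\]
All formulas in the three steps are covariant.
\end{proof}

The term $\bar X$ in \eqref{Nprime} is of first order. In the Schrieffer--Wolff series such terms are kept, and they feed back into all later orders. Here $\bar X$ is discarded, since the next step starts from $|a-R'|^2=N+O_2$. This is why the convergence is quadratic.

\subsection{Convergence}

Start from $R_0=R$ and apply Lemma \ref{lem:newton} with $\ell_k=C_1^k$. This produces $S_k$ and $R_{k+1}$. The small parameters obey $\eta_0=C_1\eps$ and $\eta_{k+1}=C_1^p\eta_k^2$. Hence
\[
\eta_k\le\zeta^{2^k},\qquad\zeta=C_1^{p+1}\eps ,
\]
and we choose $\eps_0$ so that $\zeta\le\E^{-2}$. As $\Lambda$ is finite, $R_k\to0$ and $\E^{S_0}\cdots\E^{S_k}\to\cU$ in norm. In the limit,
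\[
N\le\prod_{k\ge0}(1+\eta_k)^2\;\cU^*|a-R|^2\cU ,
\]
which is \eqref{rigid}.

The unitary $\cU$ is a time-one propagator: run the generator $2^{k+1}S_k$ during the interval $(2^{-k-1},2^{-k}]$. The tail of one of its terms beyond distance $r$ is at most
\[
2^{k+1}\zeta^{2^k}\E^{-(r/C_1^{k+1})^\gamma}\le C\zeta\,\E^{-2^k-(r/C_1^{k+1})^\gamma},
\]
and for $k\ge1$ the factor $\zeta$ on the right can be replaced by $\zeta^2$. If $C_1^{k+1}\le\sqrt r$, then $(r/C_1^{k+1})^\gamma\ge r^{\gamma/2}$. Otherwise $2^{k+1}\ge r^{\gamma_1}$, with $\gamma_1=\log2/(2\log C_1)$. So the exponential is at most $C\E^{-r^{\gamma'}}$ for any $\gamma'<\min\{\gamma/2,\gamma_1\}$, uniformly in $k$. With $S=S_0$, this proves Theorem \ref{thm:rigid}. \qed

\section{World lines and the Mott gap}\label{sec:loops}

We prove Theorem \ref{thm:hubbard}(1). A nonzero charge requires a world line that winds around the imaginary time direction. This idea was used for the Mott phase of bosons in \cite{FFU}, within a convergent cluster expansion. No such expansion is available here, because of the spins. Instead we fix the winding lines and estimate everything else by an operator norm.

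Let $m=\sqrt{(U/2-w)^2-2w^2}$ and $|\mu|<m'<m$. Let $\mathcal E$ be the lowest eigenvalue of $H_\mu=H-\mu Q$ on Fock space. We show that all ground states of $H_\mu$ have $Q=0$. This implies $E(q)-\mu q\ge E(0)$ for all $|\mu|<m$, which is the claim.

\subsection{The loop representation}

Expand $\tr(1_{Q\ne0}\E^{-\beta H_\mu})$ in a Dyson series in the hopping, and insert the joint spectral projections of the charges $n_x-1\in\{-1,0,1\}$. The series converges absolutely. Its terms are labelled by $\beta$-periodic histories of the charges, which change at events in which an electron hops from a site $y$ to a site $x$.

Draw an upward line where the charge is $+1$, a downward line where it is $-1$, and an arrow from $y$ to $x$ at each event. There are four kinds of event for the pair of charges at $(x,y)$. For
\[
(0,1)\to(1,0)\qquad\text{and}\qquad(-1,0)\to(0,-1),
\]
the line keeps its direction, and the corresponding block of $\sum_\sigma c^+_{x\sigma}c^-_{y\sigma}$ has norm $1$. For
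\[
(0,0)\to(1,-1)\qquad\text{and}\qquad(-1,1)\to(0,0),
\]
the line reverses its direction, and the block has norm $\sqrt2$. Each history thus decomposes uniquely into disjoint oriented loops, whose winding numbers add up to $Q$. To a loop $\omega$ with winding number $k$, total vertical length $|\omega|$ and $\rho$ reversals we assign the weight
\[
z(\omega)=\E^{-U|\omega|/2+\mu\beta k}\;2^{\rho/2}\prod_{\text{events of }\omega}|t(x,y)| .
\]

Fix a set $\mathcal F$ of disjoint loops, and sum over all histories that contain them. Between two consecutive events of $\mathcal F$, the set $X$ of sites occupied by $\mathcal F$ is constant. No hopping touches $X$ during this time, and the hopping elsewhere is unrestricted. The sum therefore rebuilds the semigroup of $H_\mu$ restricted to $\Lambda\setminus X$. This operator is bounded below by $\mathcal E$. Indeed, if we complete its ground state by singly occupied sites in $X$, we get a trial state for $H_\mu$ with the same energy. Consequently, the sum over all histories containing $\mathcal F$ is bounded in absolute value by
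\[
4^{|\Lambda|}\,\E^{-\beta\mathcal E}\prod_{\omega\in\mathcal F}z(\omega).
\]
If $Q\ne0$, there is at least one winding loop, and there are at most $|\Lambda|$ of them. For such a history $1=\sum_{\mathcal F}(-1)^{|\mathcal F|+1}$, where the sum is over the nonempty sets of its winding loops. It follows that
\begin{equation}\label{peierls}
\tr\big(1_{Q\ne0}\E^{-\beta H_\mu}\big)\le4^{|\Lambda|}\E^{-\beta\mathcal E}\,(\E^\Sigma-1),
\end{equation}
where $\Sigma$ is the sum and integral of $z(\omega)$ over all winding loops.

\subsection{The sum over winding loops}

A loop with winding number $k\ge1$ crosses time zero in the upward direction at some site. Followed from there, it consists of $j$ jumps and of vertical segments with lengths $s_0,\dots,s_j$ and directions $\pm$, where $\sum_i\pm s_i=k\beta$. Insert the factor $1=\E^{-m'k\beta}\prod_i\E^{\pm m's_i}$.

The length $s_j$ is determined by the others, and its factor $\E^{-(U/2-m')s_j}$ is at most one. Each other length integrates to at most $(U/2\mp m')^{-1}$, and each jump sums to at most $w$. The loops with winding number $k$ therefore contribute at most
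\[
|\Lambda|\,\E^{-(m'-|\mu|)k\beta}\sum_{j\ge0}(T^j)_{++},\qquad
T=w\begin{pmatrix}U/2-m'&0\\0&U/2+m'\end{pmatrix}^{-1}\begin{pmatrix}1&\sqrt2\\\sqrt2&1\end{pmatrix}.
\]
The nonnegative matrix $T$ has spectral radius less than one if
\[
\begin{pmatrix}U/2-m'-w&-\sqrt2\,w\\-\sqrt2\,w&U/2+m'-w\end{pmatrix}
\]
is positive definite, and this holds because $m'<m$. Negative winding numbers are treated in the same way. Hence $\Sigma\to0$ as $\beta\to\infty$ at fixed $\Lambda$. By \eqref{peierls}, $H_\mu$ has no ground state with $Q\ne0$. \qed

\appendix
\section{Locality estimates}

We use the Lieb--Robinson bound in the following form, see \cite{NSY19} and, for fermions, \cite{NSY18}. Let $F$ satisfy
\[
\sum_yF(|x-y|)\le C,\qquad\sum_zF(|x-z|)F(|z-y|)\le CF(|x-y|).
\]
Consider a time-dependent Hamiltonian consisting of arbitrary even on-site terms and of even terms $\Phi_Z\in\cA_Z$ with $\sum_{Z\ni x,y}\norm{\Phi_Z}\le vF(|x-y|)$. Then for $A\in\cA_X$ and even $B\in\cA_Y$, with $X\cap Y=\emptyset$, its Heisenberg evolution satisfies
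\begin{equation}\label{LR}
\norm{[\tau_t(A),B]}\le C\norm A\norm B\,\E^{Cv|t|}\sum_{x\in X,\,y\in Y}F(|x-y|).
\end{equation}
We need the dependence of the resulting estimates on $\ell$. As in Section \ref{sec:proof}, $\gamma$ is omitted from the norms.

\begin{lemma}\label{lem:local}
There are $C$ and $p$ such that the following holds for all $\ell\ge1$.
\begin{enumerate}
\item[(i)] $\norm{AB}_{x,\ell}\le C\norm A_{x,\ell}\norm B_{x,\ell}$ and $\norm A_{x,\ell}\le C\E^{(|x-y|/\ell)^\gamma}\norm A_{y,\ell}$.
\item[(ii)] For an interaction $\Phi$, $\norm{[\Phi,A]}_{x,C\ell}\le C\ell^p\norm\Phi_\ell\norm A_{x,\ell}$.
\item[(iii)] Let $\tau_t$ be generated by arbitrary even on-site terms and two self-adjoint, possibly time-dependent interactions with $\norm\Phi_{\gamma,1}+\ell^p\norm{\Phi'}_{\gamma,\ell}\le v$. Then
\[
\norm{\tau_t(A)}_{x,C\ell}\le C\ell^p\,\E^{Cv|t|}\norm A_{x,\ell}.
\]
More precisely, $\tau_t(A)$ differs by at most $\E^{-(r/C\ell)^\gamma}$ times the right side from the evolution of $\bE_{x,\lfloor r/4\rfloor}A$ under the terms and shells supported in $\Lambda_{x,r}$.
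\end{enumerate}
\end{lemma}

\begin{proof}
If $A'$ is supported in $\Lambda_{x,r}$, then $\norm{A-\bE_{x,r}A}\le2\norm{A-A'}$. So it suffices in each case to find some local approximation. This and the subadditivity of $r\mapsto r^\gamma$ give (i).

For (ii), decompose into shells, and recall that $\norm{A^{[r]}}\le C\E^{-(r/\ell)^\gamma}\norm A_{x,\ell}$. The commutator $[\Phi_y^{[s]},A^{[r]}]$ vanishes unless $|x-y|\le r+s$, and then it is supported in $\Lambda_{x,r+2s}$. The number of such $y$ is polynomial in $r+s$. The claim follows by summation, since $(1+r)^n\E^{-c(r/\ell)^\gamma}\le C(n,c)\,\ell^n$.

For (iii), take $F(r)=(1+r)^{-d-1}\E^{-(r/4\ell)^\gamma}$. It satisfies the two conditions above with constants independent of $\ell$. A shell that contains two sites at distance $r$ has radius at least $r/2$. Therefore the shells of $\Phi$ and $\Phi'$ satisfy the hypothesis of \eqref{LR}, with $Cv$ in place of $v$, if $p$ is large enough.

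Replace $A$ by $A'=\bE_{x,\lfloor r/4\rfloor}A$, and let $\tau'_t$ be generated by the terms and shells supported in $\Lambda_{x,r}$. By Duhamel's formula, $\norm{\tau_t(A')-\tau'_t(A')}$ is bounded by the time integral of the commutators of the $\tau'$-evolved $A'$ with the omitted shells that meet $\Lambda_{x,r}$. Such a shell either has radius at least $r/8$, or it lies outside $\Lambda_{x,3r/4}$. In the first case we bound the commutator by norms, and in the second we use \eqref{LR}. The total is at most
\[
C(1+r)^{C}\,\E^{Cv|t|}\,\E^{-(r/16\ell)^\gamma}\norm A ,
\]
and the polynomial factor is absorbed as in (ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADHH} D.~Abanin, W.~De Roeck, W.~W.~Ho, F.~Huveneers, \emph{A rigorous theory of many-body prethermalization for periodically driven and closed quantum systems}, Commun. Math. Phys. 354 (2017) 809.

\bibitem{BDL} S.~Bravyi, D.~P.~DiVincenzo, D.~Loss, \emph{Schrieffer--Wolff transformation for quantum many-body systems}, Ann. Phys. 326 (2011) 2793.

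\bibitem{BHM} S.~Bravyi, M.~B.~Hastings, S.~Michalakis, \emph{Topological quantum order: stability under local perturbations}, J. Math. Phys. 51 (2010) 093512.

\bibitem{Bu} D.~Buchholz, \emph{Harmonic analysis of local operators}, Commun. Math. Phys. 129 (1990) 631.

\bibitem{DFF} N.~Datta, R.~Fern\'andez, J.~Fr\"ohlich, \emph{Effective Hamiltonians and phase diagrams for tight-binding models}, J. Stat. Phys. 96 (1999) 545.

\bibitem{DS} W.~De Roeck, M.~Salmhofer, \emph{Persistence of exponential decay and spectral gaps for interacting fermions}, Commun. Math. Phys. 365 (2019) 773.

\bibitem{DCL} Z.~Ding, C.-F.~Chen, L.~Lin, \emph{Single-ancilla ground state preparation via Lindbladians}, Phys. Rev. Research 6 (2024) 033147.

\bibitem{FFU} R.~Fern\'andez, J.~Fr\"ohlich, D.~Ueltschi, \emph{Mott transition in lattice boson models}, Commun. Math. Phys. 266 (2006) 777.

\bibitem{FP} J.~Fr\"ohlich, A.~Pizzo, \emph{Lie--Schwinger block-diagonalization and gapped quantum chains}, Commun. Math. Phys. 375 (2020) 2039.

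\bibitem{GP} L.~Goller, M.~Porta, \emph{Stability of the $\pi$-flux phase for $\mathbb Z_2$ lattice gauge theory coupled to fermionic matter}, arXiv:2501.10065.

\bibitem{H19} M.~B.~Hastings, \emph{The stability of free Fermi Hamiltonians}, J. Math. Phys. 60 (2019) 042201.

\bibitem{HK} M.~B.~Hastings, T.~Koma, \emph{Spectral gap and exponential decay of correlations}, Commun. Math. Phys. 265 (2006) 781.

\bibitem{Kohn} W.~Kohn, \emph{Theory of the insulating state}, Phys. Rev. 133 (1964) A171.

\bibitem{Koma} T.~Koma, \emph{Stability of the spectral gap for lattice fermions}, arXiv:2005.04548.

\bibitem{Lieb} E.~H.~Lieb, \emph{The Hubbard model: some rigorous results and open problems}, arXiv:cond-mat/9311033.

\bibitem{LW} E.~H.~Lieb, F.~Y.~Wu, \emph{Absence of Mott transition in an exact solution of the short-range, one-band model in one dimension}, Phys. Rev. Lett. 20 (1968) 1445.

\bibitem{MGY} A.~H.~MacDonald, S.~M.~Girvin, D.~Yoshioka, \emph{$t/U$ expansion for the Hubbard model}, Phys. Rev. B 37 (1988) 9753.

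\bibitem{MZ} S.~Michalakis, J.~P.~Zwolak, \emph{Stability of frustration-free Hamiltonians}, Commun. Math. Phys. 322 (2013) 277.

\bibitem{NSY18} B.~Nachtergaele, R.~Sims, A.~Young, \emph{Lieb--Robinson bounds, the spectral flow, and stability of the spectral gap for lattice fermion systems}, Contemp. Math. 717 (2018) 93.

\bibitem{NSY19} B.~Nachtergaele, R.~Sims, A.~Young, \emph{Quasi-locality bounds for quantum lattice systems. I}, J. Math. Phys. 60 (2019) 061101.

\bibitem{SW} J.~R.~Schrieffer, P.~A.~Wolff, \emph{Relation between the Anderson and Kondo Hamiltonians}, Phys. Rev. 149 (1966) 491.

\bibitem{Ue} D.~Ueltschi, \emph{Analyticity in Hubbard models}, J. Stat. Phys. 95 (1999) 693.

\bibitem{Yar} D.~A.~Yarotsky, \emph{Ground states in relatively bounded quantum perturbations of classical lattice systems}, Commun. Math. Phys. 261 (2006) 799.

\bibitem{YL23} C.~Yin, A.~Lucas, \emph{Prethermalization and the local robustness of gapped systems}, Phys. Rev. Lett. 131 (2023) 050402.

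\bibitem{YL26} C.~Yin, A.~Lucas, \emph{Robust symmetry breaking in gapless quantum magnets}, arXiv:2603.13212.

\end{thebibliography}

\end{document}
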